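# Holomorphic connections over simply connected surfaces

Claude

*Autonomous unpublished manuscript*

## Introduction.

The subject of this paper is the relation between holomorphic connections on a projective manifold and its fundamental group. A holomorphic connection on a vector bundle $E$ is a $\mathbb C$-linear map $\nabla\colon E\to E\otimes\Omega^1$ satisfying the Leibniz rule. It need not be flat. Over a simply connected manifold every flat bundle is trivial, and the problem is to decide whether the same holds without flatness when the manifold is projective.

Over a curve every holomorphic connection is flat, and Weil [13] showed that a bundle has one exactly when its indecomposable summands have degree zero. Atiyah [2] proved that, over a compact Kähler manifold, a bundle with a holomorphic connection has vanishing real Chern classes. He asked whether such a bundle always has a flat holomorphic connection. Biswas [3] obtained positive answers under hypotheses on the tangent bundle and the Néron–Severi group. Lempert and Szabó [10, Corollary 1.6] proved that over a rationally connected manifold both the bundle and the connection are trivial, and they conjectured the same for every simply connected compact Kähler manifold. Biswas and Dumitrescu proved this for finite rank bundles over simply connected Calabi–Yau manifolds [4], and later answered Atiyah's question positively for all Calabi–Yau manifolds [5]. Recently Paul [12] reduced the question for projective manifolds to those which are not uniruled. The counterexamples recalled in [5] are principal bundles whose structure group is a compact torus, and they do not give vector bundles.

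Our main result (Theorem 4.3) disproves the conjecture of Lempert and Szabó in finite rank. It thus answers Atiyah's question negatively even in the simply connected case.

**Theorem.** *There exist a simply connected smooth complex projective surface $X$ and a nontrivial holomorphic vector bundle $E$ of finite rank over $X$ which has a holomorphic connection. The bundle $E$ is unstable for every polarization, and has no flat holomorphic connection.*

Let us describe the construction. Let $C$ be a hyperelliptic curve and let $\iota$ be the diagonal involution of $Y=C\times C$. The quotient $Y/\iota$ is simply connected. We construct two $\iota$-equivariant flat bundles $V$ and $W$ over $Y$. The rank of $V$ is much larger than that of $W$, but their $(-1)$-eigenspaces at each fixed point have the same dimension. The kernel of an equivariant surjection $\Phi\colon V\to W$ therefore descends to the quotient. It has a connection provided that
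$$\nabla\Phi=\Phi\circ A\tag{$*$}$$
for some holomorphic $1$-form $A$ with values in $\operatorname{End}V$. We solve $(*)$ over a branched cover of $Y$ whose quotient is still simply connected. The map $\Phi$ is a polynomial in the radicals defining the cover, and the derivative of each term is accounted for by the term of degree one less.

Section 1 contains the construction of $V$ and $W$. In Section 2 we use the large rank of $V$ to choose the coefficients of $\Phi$. In Section 3 we construct the cover and compute its fundamental group. Equation $(*)$ is solved in Section 4. The relation between logarithmic forms and holomorphic forms on cyclic covers is classical; see [7]. That the cotangent bundle of a simply connected surface can have very positive subsheaves of rank one was shown, by a different construction, by Campana [6]. The computation of the fundamental group follows ideas of Armstrong [1] and Nori [11].

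We use the following conventions. Invariant and equivariant refer to $\iota$. At a fixed point $x$, the eigenspaces of $\iota$ on the fiber of an equivariant bundle $B$ are written $B_x^\pm$. If a bundle is given with a filtration whose successive quotients are line bundles, these are called its *constituents*. Pullbacks are usually omitted from the notation. The subscript $a$ is always read modulo $2$.

## 1. Flat bundles over a product of hyperelliptic curves.

### *1.1. Choice of constants.*

No attempt is made to keep the constants small, but the order in which they are chosen matters. Set
$$N=170,\quad r=361,\quad n=2N+1,\quad s=2Nr,\quad s_1=s+20,\quad s_2=s,$$
$$\ell=4s_1,\quad R=24\ell^2,\quad \kappa=12NnR^2,\quad Z=4(\ell^2-4s_1^2)(\ell^2-4s_2^2).$$
Next choose an even integer $M\ge 12\ell\kappa Z$, large enough for Lemma 1.4. Set $p=\kappa Z(M-\kappa Z)$ and $q=Z(M-Z)$. Then
$$p\ge 6NnR^2q.\tag{1.1}$$

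Let $C$ be a hyperelliptic curve of genus $g$, where $2g+2=M$, with involution $\iota$. Let $D$ be the sum of the Weierstrass points, and write $D=D'+D''$ with $M/2$ points in each part. Finally choose a multiple $\lambda$ of $4$ with $\lambda\ge 4nM$, large enough for the very ampleness in §3.2. Let $L$ be the pullback to $C$ of $\mathcal O_{\mathbb P^1}(\lambda/2)$, with its natural linearization. Thus $\deg L=\lambda$.

We shall often use the fact that a bundle over $C$ whose constituents have degree at least $M$ has $H^1=0$.

### *1.2. Chains of line bundles.*

For $I\subseteq D$ and $d\equiv |I| \pmod 2$, let $\mathcal L(d,I)$ be the tensor product of $\mathcal O_C(I)$ with the pullback of $\mathcal O_{\mathbb P^1}((d-|I|)/2)$. It has degree $d$, and $I$ is the set of fixed points where $\iota$ acts on the fiber by $-1$. Every equivariant line bundle is of this form, and
$$H^i(C;\mathcal L(d,I))^\iota=H^i(\mathbb P^1;\mathcal O((d-|I|)/2)).$$
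As ordinary line bundles, $\mathcal L(d,I)$ and $\mathcal L(d,I')$ are isomorphic only if $I'=I$ or $I'=D-I$.

**Lemma 1.1.** *Let $P_k=\mathcal L(d_k,I_k)$, $1\le k\le\rho$, be pairwise nonisomorphic as ordinary line bundles. Suppose that $d_1\ge\dots\ge d_\rho$, that $\sum d_k=0$, and that the symmetric difference of $I_k$ and $I_{k+1}$ has at least $d_k-d_{k+1}+4$ elements. Then there is an equivariant bundle $\beta$ with an invariant holomorphic connection and an equivariant filtration $0=\beta_0\subset\dots\subset\beta_\rho=\beta$ such that $\beta_k/\beta_{k-1}\cong P_k$.*

*Proof.* The last hypothesis says that $\operatorname{Ext}^1(P_{k+1},P_k)^\iota\neq0$. Since $C$ is a curve, the map $\operatorname{Ext}^1(P_{k+1},\beta_k)^\iota\to\operatorname{Ext}^1(P_{k+1},P_k)^\iota$ is onto. Thus we can construct $\beta$ inductively so that none of the extensions $\beta_{k+1}/\beta_{k-1}$ splits.

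Since $\operatorname{Hom}(P_k,P_j)=0$ for $k<j$, every endomorphism of $\beta$ preserves the filtration. It acts by a scalar on each $P_k$, and these scalars are equal because the extensions do not split. Hence $\beta$ is indecomposable. It has degree zero, so it has a holomorphic connection by Weil's theorem. Now average this connection under $\iota$. ∎

We call such a bundle a *chain*.

### *1.3. Four bundles and their filtrations.*

Let $c\in\{\pm s_1,\pm s_2\}$ and $e\in\{1,\kappa\}$. A *height* is an integer $t\equiv2\pmod 4$ with $|t|<\ell\lambda$. Set
$$\mu_c(t)=\ell+2c\operatorname{sgn}(t),\qquad\text{so that}\quad \ell/2\le\mu_c(t)\le3\ell/2 .$$
For each height $t$, in decreasing order, take $\mu_c(t)$ line bundles $\mathcal L(t-c\lambda,I)$ with
$$|I|=eZ\mu_c(-t)/\mu_c(t).$$
This number is a positive multiple of $4$ and is at most $3\kappa Z$. To specify the sets $I$, order $D'$ cyclically, choose a starting point, and let the sets be consecutive intervals, each beginning just after the preceding one ends.

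Any $2\ell$ consecutive intervals are disjoint, and consecutive degrees differ by at most $4$. The sum of the degrees is
$$\frac{\ell\lambda}{4}\Big[(\ell+2c)\Big(\frac{\ell\lambda}2-c\lambda\Big)+(\ell-2c)\Big(-\frac{\ell\lambda}2-c\lambda\Big)\Big]=0.$$
So Lemma 1.1 gives a chain, of rank $\rho=\ell^2\lambda/2$.

**Definition 1.2.** Let $B'$ be the direct sum of $M/2$ such chains, one for each starting point in $D'$. Define $B''$ in the same way using $D''$, and let $B(c,e)=B'\oplus B''$. For $a=1,2$ set
$$U_a=B(s_a,1),\qquad Q_a=B(-s_a,\kappa),\qquad \tilde U_a=U_a'(-nD')\oplus U_a''(-nD'')\subset U_a.$$
The *level* of a constituent of height $t$ is $\lfloor t/\lambda\rfloor$ in $U_a$, and $\lfloor t/\lambda\rfloor+3$ in $Q_a$.

Thus the levels of $U_a$ run from $-\ell$ to $\ell-1$. Each chain has at least $\rho/4\ell$ constituents of each of its levels. At every $x\in D$, the graded piece of height $t$ of $B=B(c,e)$ satisfies
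$$\dim\operatorname{gr}_tB_x=M\mu_c(t),\qquad \dim\operatorname{gr}_tB_x^-=eZ\mu_c(-t).\tag{1.2}$$
If $x\in D'$, then $B_x^-\subseteq B'_x$, and similarly for $D''$.

Let $F^iB$ be the subbundle formed by the constituents of level at least $i$. For two of our bundles, let $F^i\mathcal Hom(B_1,B_2)$ be the bundle of maps sending $F^jB_1$ into $F^{i+j}B_2$ for all $j$. Its constituents are the $\mathcal Hom(u,v)$ such that the level of $v$ exceeds that of $u$ by at least $i$. Twists and subsheaves are given the induced filtrations. The degrees of the constituents satisfy
$$\begin{aligned}
\deg&>(i-1+s_a-s_{a'})\lambda&&\text{in } F^i\mathcal Hom(U_a,U_{a'}),\\
3\ell\lambda>\deg&>(i-4+2s)\lambda&&\text{in } F^i\mathcal Hom(U_a,Q_{a'}).
\end{aligned}\tag{1.3}$$

**Lemma 1.3.** *Let $\mathcal H=\mathcal Hom(B_1,B_2)$, where $B_1,B_2$ are among the $U_a,Q_a$.*

(i) $\nabla F^i\mathcal H\subseteq F^{i-1}\mathcal H\otimes\Omega^1_C$.

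(ii) *A horizontal germ of $\mathcal H$ at $x$ whose value lies in $F^i\mathcal H_x$ is congruent modulo $\mathfrak m_x^n\mathcal H$ to a germ of $F^{i-2}\mathcal H$.*

*Proof.* Let $B^{\ge d}$ be formed by the constituents of degree at least $d$. The map $B^{\ge d}\to(B/B^{\ge d-M})\otimes\Omega^1_C$ induced by $\nabla$ is linear, and it vanishes for reasons of degree. Hence $\nabla$ lowers the degree filtration by at most $M$, and the level by at most one. This gives (i).

Give $\mathcal H$ the induced degree filtration. Again $\nabla$ lowers it by at most $M$. For a constant $d_0$ independent of $i$, we have
$$\mathcal H^{\ge d_0+i\lambda}\subseteq F^i\mathcal H\subseteq\mathcal H^{\ge d_0+(i-1)\lambda}.$$
Let $y$ be a coordinate at $x$ and let $\xi$ be a germ of $F^i\mathcal H$ with the given value. The horizontal germ is congruent modulo $y^n$ to $\sum_{k<n}(-y)^k\nabla_{\partial/\partial y}^k\xi/k!$. Since $nM\le\lambda$, this lies in $F^{i-2}\mathcal H$. ∎

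**Lemma 1.4.** *If $M$ is sufficiently large, independently of $\lambda$, then for every $x\in D$ there are isomorphisms*
$$(U_{a,x}^-)^{\oplus(M-\kappa Z)}\cong(Q_{a,x}^+)^{\oplus Z},\qquad (U_{a,x}^+)^{\oplus\kappa Z}\cong(Q_{a,x}^-)^{\oplus(M-Z)}$$
*which match bases adapted to the filtrations, and raise the level of each basis vector by $2$, $3$ or $4$.*

*Proof.* Write $\mu=\mu_{s_a}$. By (1.2), the graded pieces of height $t$ have dimensions
$$\begin{aligned}
U_{a,x}^-&:\ Z\mu(-t),& Q_{a,x}^+&:\ M\mu(-t)-\kappa Z\mu(t),\\
Q_{a,x}^-&:\ \kappa Z\mu(t),& U_{a,x}^+&:\ M\mu(t)-Z\mu(-t).
\end{aligned}$$
Hence the total dimensions in the statement agree.

For each space, consider the distribution of $\lfloor t/\lambda\rfloor$ on an adapted basis, normalized to have total mass one. It does not depend on $\lambda$. In each row, the distribution on the left is independent of $M$ and gives mass at least $1/4\ell$ to each of the $2\ell$ values. The distribution on the right tends to it as $M\to\infty$. Take $M$ so large that the cumulative distributions differ by less than $1/4\ell$. Order the bases of the two direct sums by height and match them in order. Then $\lfloor t/\lambda\rfloor$ changes by at most one. ∎

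### *1.4. The bundles $V$ and $W$.*

Let $Y=C\times C$, with $\iota$ acting diagonally. Its fixed set is $\Sigma=D\times D$, with ideal sheaf $\mathcal I$. Write $\mathcal O(i,j)=L^i\boxtimes L^j$ and $\mathcal O(i)=\mathcal O(i,i)$. Set
$$V_a=(U_a\boxtimes U_{a+1})^{\oplus p},\qquad \tilde V_a=(\tilde U_a\boxtimes\tilde U_{a+1})^{\oplus p},\qquad W_a=(Q_a\boxtimes Q_{a+1})^{\oplus q},$$
$$V=V_1\oplus V_2,\qquad W=W_1\oplus W_2,\qquad\Lambda_1=\mathcal O(-2,39),\qquad\Lambda_2=\mathcal O(39,-2).$$
The bundles $V$ and $W$ have invariant flat connections $\nabla$.

The bundles of homomorphisms between the $V_a$, $\tilde V_a$ and $W_a$ are direct sums of external products. We filter them by $F^i(\mathcal H\boxtimes\mathcal H')=F^i\mathcal H\boxtimes F^i\mathcal H'$. Then $F^i\circ F^j\subseteq F^{i+j}$. On $\mathcal Hom(V,W)$ we have $\nabla F^i\subseteq F^{i-1}\otimes\Omega_Y^1$.

Call a bundle over $Y$ *positive* if it is a direct sum of bundles $\mathcal H\boxtimes\mathcal H'$, where all constituents of $\mathcal H$ and $\mathcal H'$ have degree at least $\lambda$. By (1.3):

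- The bundle $F^{-7}\mathcal Hom(V_a,V_{a+1})\otimes\Lambda_a$ is positive. In fact the constituents of both factors have degree greater than $10\lambda$.
- For $i\ge-7$ and $t,t'\le 2s-12$, the bundle $F^i\mathcal Hom(V_a,W_{a'})(-t,-t')$ is positive, and so is its tensor product with $\Omega^1_Y$.

**Lemma 1.5.** *Let $\mathcal G=\mathcal H\boxtimes\mathcal H'$ be positive and let $0\le k\le n$. Then $H^0(\mathcal G)\to\mathcal G/\mathcal I^k\mathcal G$ is onto, $H^i(\mathcal I^k\mathcal G)=0$ for $i>0$, and*
$$H^0(\mathcal I^k\mathcal G)=\sum_{i+j=k}H^0(\mathcal H(-iD))\otimes H^0(\mathcal H'(-jD)).$$

*Proof.* Choose coordinates and frames at the points of $D$. We have $H^1(\mathcal H(-nD))=0$. So $H^0(\mathcal H)$ has a basis consisting of a basis of $H^0(\mathcal H(-nD))$ together with lifts of the monomial basis of $\mathcal H/\mathcal H(-nD)$. The same holds for $\mathcal H'$. The first and last statements are read off from the product basis. The second follows from the first and the Künneth formula. ∎

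**Proposition 1.6.** *There is an invariant $\theta_a\in H^0(F^0\mathcal Hom(V_a,W_a))$ with the following properties at every $x\in\Sigma$:*

(i) *$\theta_a(x)$ is surjective, and is an isomorphism on the $(-1)$-eigenspaces;*

(ii) *$\nabla\theta_a\equiv0$ modulo $\mathcal I^{n-1}$;*

(iii) *there is a germ $\tau$ of $F^{-6}\mathcal Hom(W_a,V_a)$ with $\theta_a\tau\equiv\operatorname{Id}$ modulo $\mathcal I^n$;*

(iv) $\theta_a(\tilde V_a)\subseteq\mathcal I^nW_a$.

*Proof.* We first define an equivariant linear map $\theta_x\colon V_{a,x}\to W_{a,x}$. The $(-1)$-eigenspace of $U_a\boxtimes U_{a+1}$ is $(U_a^-\otimes U_{a+1}^+)\oplus(U_a^+\otimes U_{a+1}^-)$. By the choice of $p$ and $q$, tensor products of the isomorphisms of Lemma 1.4 give an isomorphism $V_{a,x}^-\to W_{a,x}^-$. It raises both levels of each basis vector by $2$, $3$ or $4$.

Suppose that $x\in D'\times D'$; the other three cases are the same. By (1.2), each graded piece of $(U_a')^+$ has dimension at least $M\ell/8$, while each graded piece of $Q_a$ has dimension at most $3M\ell/2$. Since $p\ge144q$, there is a surjection
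$$\big((U_a')^+\otimes(U_{a+1}')^+\big)^{\oplus p}\to W_{a,x}^+$$
which sends each adapted basis vector either to zero or to a basis vector with both levels greater by $3$. Let $\theta_x$ be zero on the remaining summands of $V_{a,x}^+$. Then $\theta_x$ lies in $F^2$, has a right inverse $\tau_x$ in $F^{-4}$, and vanishes on $(U_a''\boxtimes U_{a+1}'')^{\oplus p}$.

Extend $\theta_x$ and $\tau_x$ to horizontal germs $\hat\theta$ and $\hat\tau$. Then $\hat\theta$ is invariant and $\hat\theta\hat\tau=\operatorname{Id}$. By Lemma 1.3, these germs are congruent modulo $\mathcal I^n$ to germs of $F^0$ and $F^{-6}$ respectively. By Lemma 1.5 and averaging, there is an invariant global section $\theta_a$ of $F^0$ which is congruent to $\hat\theta$ modulo $\mathcal I^n$ at each $x$. This gives (i), (ii) and (iii).

To see (iv) at $x\in D'\times D'$, note that $\hat\theta$ vanishes identically on $(U_a''\boxtimes U_{a+1}'')^{\oplus p}$. The other three summands of $\tilde V_a$ are contained in $\mathcal I^nV_a$ near $x$. ∎

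## 2. A surjectivity theorem.

The goal of this section is Theorem 2.4. It provides finitely many twisted homomorphisms $\delta_\nu$ from $V$ to $W$ whose compositions with a twisted endomorphism of $V$ can be prescribed independently. The essential point is that the number of copies of $U_a$ used in Proposition 2.2 depends on neither $M$ nor $\lambda$.

### *2.1. The case of a curve.*

A *block* is a bundle $\mathcal P=(v'\oplus v'')^{\oplus3\ell}$, where $v'=\mathcal L(d,I')$ and $v''=\mathcal L(d,I'')$, with $I'\subseteq D'$ and $I''\subseteq D''$. We set $\tilde{\mathcal P}=(v'(-nD')\oplus v''(-nD''))^{\oplus3\ell}$.

**Lemma 2.1.** *Let $\mathcal P$ be a block as above and let $w=\mathcal L(d_1,\emptyset)$, where $\lambda\le d_1-d\le3\ell\lambda$. There is an invariant map $\mathcal P\to w$ such that $H^0(\tilde{\mathcal P}\otimes\xi)\to H^0(w\otimes\xi)$ is onto for every line bundle $\xi$ with $d+\deg\xi\ge4\lambda$.*

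*Proof.* Write $w=w_0\otimes L^k$, where $\lambda\le\deg w_0-d<2\lambda$ and $0\le k<3\ell$. General invariant maps $v'\to w_0$ and $v''\to w_0$ vanish on $I'$ and $I''$ respectively, and otherwise on disjoint subsets of $C-D$. They therefore give a surjection
$$v'(-nD')\oplus v''(-nD'')\to w_0 .$$
Its kernel has degree greater than $d-2\lambda-nM$. Hence it is surjective on sections after tensoring with $\xi$.

Let $x_0,x_1$ be invariant sections of $L$ with no common zero. The monomials $x_0^ix_1^{k-i}$ give a surjection $w_0^{\oplus(k+1)}\to w$ with kernel $(w_0\otimes L^{-1})^{\oplus k}$, as in Castelnuovo's pencil trick. This too is surjective on sections after tensoring with $\xi$. Compose it with $k+1$ copies of the first map, and send the remaining summands of $\mathcal P$ to zero. ∎

For an equivariant bundle $B$ over $C$, let $B^\flat$ be the subsheaf of sections whose value at each $x\in D$ lies in $B_x^+$. Define $B^\sharp$ similarly using $B_x^-$. Both functors are exact, and
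$$B^\flat+B^\sharp=B,\qquad B^\flat\cap B^\sharp=B(-D),\qquad \mathcal L(d,I)^\flat=\mathcal L(d-|I|,\emptyset).$$

**Proposition 2.2.** *Let $U,U_0\in\{U_1,U_2\}$ and $Q\in\{Q_1,Q_2\}$. Let $T$ be an equivariant line bundle with $-s\lambda\le\deg T\le0$. Let $\Lambda$ be a line bundle such that the constituents of $F^{-7}\mathcal Hom(U_0,U)\otimes\Lambda$ have degree at least $4\lambda$. Then there is an invariant $\gamma\in H^0(F^0\mathcal Hom(U^{\oplus R},(Q\otimes T)^\flat))$ such that composition with $\gamma$ is a surjection*
$$H^0(F^{-7}\mathcal Hom(U_0,\tilde U^{\oplus R})\otimes\Lambda)\to H^0(F^{-7}\mathcal Hom(U_0,(Q\otimes T)^\flat)\otimes\Lambda).$$
*The same holds with $\sharp$ in place of $\flat$ and with $\gamma$ anti-invariant.*

*Proof.* The last statement follows from the first by changing the sign of the linearization of $T$.

The bundle $Q$ is a sum of $M$ chains, and $U$ is a sum of $M/2$ pairs $\beta'\oplus\beta''$, with $\beta'\subset U'$ and $\beta''\subset U''$. Since $R=24\ell^2$, we may use each pair twice. So it suffices to replace $Q$ by one chain $\beta$, and $U^{\oplus R}$ by $\mathcal A=(\beta'\oplus\beta'')^{\oplus12\ell^2}$.

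Let $\mathcal B_1\subset\dots\subset\mathcal B_\rho=(\beta\otimes T)^\flat$ be the filtration of the target, with quotients $w_j$. The bundle $\mathcal A$ has a filtration $\mathcal A_1\subset\mathcal A_2\subset\cdots$ refining the level filtration, whose quotients are blocks. Each position in the chain contributes $4\ell$ blocks, so there are at least $\rho$ blocks of each level. Levels are nonincreasing along both filtrations. We can therefore choose $i_1<\dots<i_\rho$ so that the block $\mathcal P_j=\mathcal A_{i_j}/\mathcal A_{i_j-1}$ has level $\min(\operatorname{level}w_j,\ell-1)$.

By (1.3), Lemma 2.1 applies and gives a map $\mathcal P_j\to w_j$. Every level of $\mathcal A/\mathcal A_{i_j-1}$ is at most every level of $\mathcal B_j$. Hence every map between these bundles lies in $F^0$, and the constituents of $\mathcal Hom(\mathcal A/\mathcal A_{i_j-1},\mathcal B_j)$ have degree at least $\lambda$. By the vanishing of $H^1$, the map $\mathcal P_j\to w_j$ is induced by an invariant map $\gamma_j\colon\mathcal A/\mathcal A_{i_j-1}\to\mathcal B_j$.

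Set $\gamma=\sum\gamma_j$. For $k>j$ the map $\gamma_k$ vanishes on $\mathcal A_{i_j}$, and for $k<j$ its image lies in $\mathcal B_{j-1}$. Thus $\gamma(\mathcal A_{i_j})\subseteq\mathcal B_j$, and the induced map $\mathcal A_{i_j}\to w_j$ factors through the chosen map $\mathcal P_j\to w_j$.

Let $u$ be a constituent of $U_0$, of level $i$, and let $\xi=u^{-1}\otimes\Lambda$. If $w_j$ has level at least $i-7$, then so does $\mathcal P_j$, since $i\le\ell-1$. Then all constituents of $\mathcal A_{i_j}\otimes\xi$ have degree at least $4\lambda$. So both maps
$$H^0(\tilde{\mathcal A}_{i_j}\otimes\xi)\to H^0(\tilde{\mathcal P}_j\otimes\xi)\to H^0(w_j\otimes\xi)$$
are onto. By induction on $j$, the map $H^0(F^{i-7}\tilde{\mathcal A}\otimes\xi)\to H^0(F^{i-7}\mathcal B_\rho\otimes\xi)$ is onto.

The filtration of $U_0$ by its constituents induces filtrations of the two bundles in the statement. The maps just considered are the maps on sections of their graded pieces. Since $H^1(F^{i-7}\tilde{\mathcal A}\otimes\xi)=0$, the proposition follows by induction along this filtration. ∎

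### *2.2. The case of the product.*

Set $\mathfrak A_a=H^0(F^{-7}\mathcal Hom(V_a,\tilde V_{a+1})\otimes\Lambda_a)$.

**Lemma 2.3.** *Let $0\le k\le N$ and $0\le t\le Nr$, and fix $a,a'$. Let $V^\circ$ be the sum of $2nR^2q$ of the $p$ summands of $V_{a+1}$. There is an invariant*
$$\gamma\in H^0(\mathcal I^{2k}F^0\mathcal Hom(V_{a+1},W_{a'})(-t)),$$
*zero on the other summands, such that every element of*
$$H^0(\mathcal I^{2k+1}F^{-7}\mathcal Hom(V_a,W_{a'})\otimes\Lambda_a(-t))$$
*is of the form $\gamma\alpha$, where $\alpha\in\mathfrak A_a$ has values in $V^\circ$.*

*Proof.* We may treat one of the $p$ summands of $V_a$ and one of the $q$ summands of $W_{a'}$ at a time, using $2nR^2$ summands of $V_{a+1}$. The bundle $F^{-7}\mathcal Hom\otimes\Lambda_a(-t)$ is then a positive bundle $\mathcal H\boxtimes\mathcal H'$.

Let $G_i=H^0(\mathcal H(-iD))$. Let $G_i^\flat,G_i^\sharp\subseteq G_i$ be the targets in Proposition 2.2 for $T=L^{-t}(-iD)$. Both contain $G_{i+1}$. Their sum is $G_i$, because $H^1(\mathcal H(-(i+1)D))=0$. Use the same notation, with primes, for the second factor.

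For each of the $2k+1\le n$ pairs $(i,j)$ with $i+j=2k$, take the external product of the two $\flat$ maps of Proposition 2.2, and the external product of the two $\sharp$ maps. Both products are invariant, lie in $\mathcal I^{2k}F^0$, and use $R^2$ summands. Let $\gamma$ be the sum of all of these, placed on disjoint summands. By the Künneth formula, the image of $\alpha\mapsto\gamma\alpha$ contains
$$G_i^\flat\otimes G_j'^\flat+G_i^\sharp\otimes G_j'^\sharp\ \supseteq\ G_{i+1}\otimes G_j'+G_i\otimes G'_{j+1}.$$
Now apply Lemma 1.5. ∎

Let $\mathcal J$ consist of the symbol $0$ and the pairs $(j,k)$ with $1\le j\le3$ and $1\le k\le N-1$. Set $|0|=0$ and $|(j,k)|=k$. Write
$$\mathcal H_k=\bigoplus_a\mathcal Hom(V_a,W_{a+k})\subset\mathcal Hom(V,W).$$
This bundle depends only on the parity of $k$.

**Theorem 2.4.** *There are invariant sections*
$$\delta_\nu\in H^0(\mathcal I^{2|\nu|}F^0\mathcal H_{|\nu|}(-r|\nu|)),\qquad\nu\in\mathcal J,$$
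*with the following properties.*

(i) *At each $x\in\Sigma$, the map $\delta_0(x)$ is surjective and is an isomorphism on the $(-1)$-eigenspaces. Moreover $\nabla\delta_0\equiv0$ modulo $\mathcal I^{2N-1}$.*

(ii) *Let $\nu\in\mathcal J$, let $k=|\nu|$, and let*
$$\psi\in H^0(\mathcal I^{2k+1}F^{-1}\mathcal Hom(V_a,W_{a+k+1})\otimes\Lambda_a(-rk)).$$
*Then there is an $\alpha\in H^0(\mathcal Hom(V_a,V_{a+1})\otimes\Lambda_a)$ such that $\delta_\nu\alpha=\psi$, and $\delta_{\nu'}\alpha=0$ for all $\nu'\ne\nu$.*

*Proof.* Fix $a$. We define the $\delta_\nu$ on $V_{a+1}$.

For $\nu\ne0$, let $\gamma_\nu$ be given by Lemma 2.3 with $k=|\nu|$, $t=r|\nu|$ and $a'=a+1+|\nu|$. Let $\gamma_0$ be given by that lemma with $k=N$, $t=0$ and $a'=a+1$. By (1.1), these $3N-2$ maps can be placed on disjoint summands of $V_{a+1}$. Let $\mathfrak T_\nu$ be the second space of sections displayed in the lemma, and let $\mathfrak T=\bigoplus\mathfrak T_\nu$. Then there is a linear map $S\colon\mathfrak T\to\mathfrak A_a$ such that
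$$\gamma_\nu S(\chi)=\chi_\nu\qquad\text{for all }\chi=(\chi_\nu)\in\mathfrak T .$$

Set $\delta_\nu=\gamma_\nu$ for $\nu\neq0$, and $\delta_0=\gamma_0+\epsilon\theta_{a+1}$. For $\epsilon\ne0$, statement (i) follows from Proposition 1.6.

Since $n=2N+1$, part (iv) of that proposition gives $\theta_{a+1}\mathfrak A_a\subseteq\mathfrak T_0$. Thus $\chi\mapsto(\delta_\nu S(\chi))_\nu$ is an endomorphism of the finite-dimensional space $\mathfrak T$. It is the identity for $\epsilon=0$, and we fix $\epsilon\ne0$ for which it is invertible. Then every element of $\mathfrak T$ has the form $(\delta_\nu\alpha)_\nu$. This proves (ii) for $\nu\ne0$.

Suppose that $\nu=0$. By Lemma 1.5, there is an $\alpha_1\in H^0(F^{-7}\mathcal Hom(V_a,V_{a+1})\otimes\Lambda_a)$ such that $\alpha_1\equiv\epsilon^{-1}\tau\psi$ modulo $\mathcal I^n$ at each point of $\Sigma$. Here $\tau$ is the germ given by Proposition 1.6(iii) for $\theta_{a+1}$. Since $\psi$ vanishes on $\Sigma$, so does $\alpha_1$. It follows that $\gamma_{\nu'}\alpha_1\in\mathfrak T_{\nu'}$ for every $\nu'$. Also $\epsilon\theta_{a+1}\alpha_1-\psi\in\mathfrak T_0$. Hence
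$$\big(\delta_0\alpha_1-\psi,\ (\delta_{\nu'}\alpha_1)_{\nu'\ne0}\big)\in\mathfrak T.$$
Write this element as $(\delta_{\nu'}\alpha_2)_{\nu'}$ and take $\alpha=\alpha_1-\alpha_2$. ∎

## 3. A simply connected surface.

### *3.1. Twisted logarithmic forms.*

Let $u_0,u_1$ be sections of $L$ on the first factor of $Y$ with no common zero, and let $v_0,v_1$ be such sections on the second factor. Set $u=u_1/u_0$, $v=v_1/v_0$, and
$$m_\pm=u^{\pm1}v^{40},\qquad\varphi_+=u_1v_1^{40}-u_0v_0^{40},\qquad\varphi_-=u_0v_1^{40}-u_1v_0^{40}.$$
Define rational sections of $\Omega_Y^1(1,-40)$ by
$$\sigma_{1,\pm}=\frac{u_0u_1}{\varphi_\pm}\,d\log m_\pm .$$
A direct calculation gives
$$\sigma_{1,+}=\frac{u_0}{v_1^{40}}\,d\log(1-m_+)=\frac{u_1}{v_0^{40}}\,d\log(1-m_+^{-1}).\tag{3.1}$$
The same formula holds for $\sigma_{1,-}$, with $m_-$ in place of $m_+$ and with $u_0,u_1$ interchanged.

Interchanging the roles of the $u_i$ and the $v_i$, we obtain sections $\varphi'_\pm$ of $\mathcal O(40,1)$ and rational sections $\sigma_{2,\pm}$ of $\Omega^1_Y(-40,1)$. Set
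$$\varphi=u_0u_1v_0v_1\,\varphi_+\varphi_-\varphi_+'\varphi_-'\in H^0(\mathcal O(84)).$$
The Wronskians $\omega_u=u_0u_1\,d\log u$ and $\omega_v=v_0v_1\,d\log v$ are holomorphic sections of $\Omega^1_C\otimes L^2$. Let $J\in H^0(\mathcal O(5))$ be the product of $u_0u_1v_0v_1\cdot(\omega_u\boxtimes\omega_v)$ with a section of the globally generated bundle $\mathcal O(1)\otimes K_Y^{-1}$. Since $L$ is very ample, general choices make $\varphi J$ nonzero at every point of any given finite set.

**Lemma 3.1.** *For $a=1,2$ there are $\mathcal O_Y$-linear maps $\pi_{a,\pm}\colon\Omega^1_Y\to\Lambda_a(6)$ such that, for every local $1$-form $\xi$,*
$$J\xi=\sigma_{a,+}\,\pi_{a,+}(\xi)+\sigma_{a,-}\,\pi_{a,-}(\xi).$$

*Proof.* By symmetry take $a=1$. Write $\xi=\xi_1+\xi_2$ according to the two factors of $Y$. By the definition of $J$, the quotients $J\xi_1/(u_0u_1\,d\log u)$ and $J\xi_2/(u_0u_1\,d\log v)$ are holomorphic. Now use
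$$2u_0u_1\,d\log u=\varphi_+\sigma_{1,+}-\varphi_-\sigma_{1,-},\qquad 80u_0u_1\,d\log v=\varphi_+\sigma_{1,+}+\varphi_-\sigma_{1,-}.$$
The coefficients are sections of $\mathcal O(4,45)=\Lambda_1(6)$. ∎

### *3.2. Construction of the surface.*

Make three sets of choices as above, indexed by $j=1,2,3$. We require that the three sections $\varphi_jJ_j\cdot\iota^*(\varphi_jJ_j)$ have no common zero, and that none of them vanishes at a point of $\Sigma$. To achieve this, choose the second so that it is nonzero at some point of each component of the zero set of the first. Then choose the third so that it is nonzero at the finitely many common zeros of the first two.

The bundle $\mathcal O(1)$ descends to an ample bundle on $Y/\iota$, whose square is very ample for $\lambda$ large. Let $(h_1,h_2,h_3)$ be a general triple of invariant sections of $\mathcal O(2)$. Define invariant sections
$$f_j=\varphi_j\cdot\iota^*\varphi_j\cdot h_j\in H^0(\mathcal O(N)),\qquad\Gamma_j=f_j\cdot J_j\cdot\iota^*J_j\in H^0(\mathcal O(180)).$$
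The $\Gamma_j$ have no common zero, and none of them vanishes at a point of $\Sigma$. Since their divisors are ample, no two have a common component.

Consider the cover of $Y$ defined by
$$z_j^N=f_j,\qquad j=1,2,3,$$
where $z_j$ is a section of the pullback of $\mathcal O(1)$. It is irreducible, because $f_j$ vanishes simply along $h_j=0$ and the other two $f_i$ do not vanish identically there. Lift $\iota$ so that the $z_j$ are invariant. Let $\tilde Y$ be an equivariant projective resolution of the cover which is an isomorphism over the smooth locus.

The map $\tilde Y\to Y$ is étale over $\Sigma$, and the fixed points of $\iota$ on $\tilde Y$ are exactly the points over $\Sigma$. Hence $\tilde Y/\iota$ has only ordinary double points. **Let $X$ be its minimal resolution.**

**Lemma 3.2.** *Let $\sigma_{a,\pm}$ belong to the $j$-th set of choices. Then $z_j\sigma_{a,\pm}$ is a holomorphic section of $\Omega^1_{\tilde Y}\otimes\Lambda_a^{-1}$.*

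*Proof.* By (3.1), $\sigma_{a,\pm}$ is locally a holomorphic multiple of $d\log G$, where $G$ is a rational function which is a unit wherever $\varphi_j\ne0$. On the smooth surface $\tilde Y$, the form $d\log G$ has at most simple poles. They lie along curves on which $\varphi_j$ vanishes, and $z_j$ vanishes on every such curve. ∎

### *3.3. The fundamental group.*

We use the following form of the Lefschetz theorem [8], [9]. If $\mathcal Z$ is a smooth connected locally closed subvariety of projective space, of dimension at least three, then for a general hyperplane $H$ the map $\pi_1(\mathcal Z\cap H)\to\pi_1(\mathcal Z)$ is an isomorphism.

**Proposition 3.3.** *The surface $X$ is simply connected.*

*Proof.* Let $Y_0=(Y-\Sigma)/\iota$. Let $Y_1$ be the complement in $Y_0$ of the curves $\varphi_j\cdot\iota^*\varphi_j=0$, and let $H_j$ be the smooth irreducible curve $h_j=0$. Set $\Pi=\pi_1(Y_1-\bigcup H_j)$, and let $\eta_j\in\Pi$ be a meridian of $H_j$.

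We claim that $\eta_j$ is central. Embed $Y/\iota$ by the invariant sections of $\mathcal O(2)$. Let $\mathcal Z$ be the affine cone over $Y_1-\bigcup_{i\ne j}H_i$, with the vertex removed. It is a principal $\mathbb C^*$-bundle over this surface, so the class of a fiber is central in $\pi_1(\mathcal Z)$. The general hyperplane section $\{h_j=1\}$ of $\mathcal Z$ projects isomorphically onto $Y_1-\bigcup H_i$. Under the resulting isomorphism $\Pi\cong\pi_1(\mathcal Z)$, the meridian $\eta_j$ becomes the inverse of the class of a fiber. This proves the claim.

The cover corresponds to a homomorphism $\Pi\to(\mathbb Z/N)^3$ sending the $\eta_j$ to the standard basis. Its kernel $\Pi'$ is the fundamental group of a Zariski open subset of $X$, and hence surjects onto $\pi_1(X)$. By the claim, the kernel of $\Pi\to\pi_1(Y_1)$ is the central subgroup generated by the $\eta_j$. Hence $\Pi'\to\pi_1(Y_1)$ is onto, with kernel generated by the $\eta_j^N$. These are meridians of curves in $X$, and so are trivial in $\pi_1(X)$. We obtain a surjection $\pi_1(Y_1)\to\pi_1(X)$.

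Let $P$ be a component of $\varphi_j\cdot\iota^*\varphi_j=0$, of multiplicity $e$, with meridian $\zeta$. The curve $H_j$ meets $P$ transversally at a smooth point lying on no other branch curve. In suitable coordinates there, $f_j=x^ey$. Choose $e'>0$ with $e+e'\equiv0\pmod N$. The punctured disk $(x,y)=(t,t^{e'})$ lifts to $X$, and the lift extends over $t=0$ because $X$ is projective. Its boundary $\zeta\eta_j^{e'}$ is therefore trivial in $\pi_1(X)$. This element maps to $\zeta$ in $\pi_1(Y_1)$. So our surjection factors through $\pi_1(Y_0)$.

The cover is trivial near each double point of $Y/\iota$. A neighborhood of each exceptional curve of $X$ over such a point is simply connected. Thus the local fundamental groups of the double points map trivially to $\pi_1(X)$, and it remains to see that they normally generate $\pi_1(Y_0)$.

The orbifold fundamental group $\mathcal T$ of $C/\iota$ is generated by involutions $c_1,\dots,c_M$, each of which has a fixed point in the universal cover of $C$. The group $\pi_1(Y_0)$ consists of the pairs in $\mathcal T\times\mathcal T$ whose two entries have the same image in $\langle\iota\rangle$. It is generated by the pairs $(c_i,c_j)$, and each of these generates the local group at a double point. ∎

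## 4. Construction of the connection.

### *4.1. A horizontal homomorphism.*

Set $w_j=z_j\Gamma_j^2$. This is an invariant section of $\mathcal O(r)$ over $\tilde Y$, since $r=1+2\cdot180$. Its $N$-th power $f_j\Gamma_j^{2N}$ is defined over $Y$. With the $\delta_\nu$ of Theorem 2.4, define an invariant homomorphism of bundles over $\tilde Y$ by
$$\Phi=\delta_0+\sum_{j=1}^3\sum_{k=1}^{N-1}w_j^k\,\delta_{(j,k)}\colon V\to W.$$
Call a $1$-form on $\tilde Y$ with values in $\mathcal Hom(V,W)$ *divisible* if it equals $\Phi\circ A$ for some $A\in H^0(\tilde Y;\Omega^1_{\tilde Y}\otimes\mathcal End\,V)$. The divisible forms are a vector space.

**Lemma 4.1.** *Let $1\le j\le3$ and $0\le k\le N-1$, and let*
$$\xi\in H^0(Y;\mathcal I^{2k+1}F^{-1}\mathcal H_{k+1}\otimes\Omega^1_Y(-rk-6)).$$
*Then $w_j^kz_jJ_j\,\xi$ is divisible.*

*Proof.* Apply Lemma 3.1, for the $j$-th set of choices and the index $a$, to the restriction of $\xi$ to $V_a$. This writes $J_j\xi$ as a sum of four terms $\sigma_{a,\pm}\psi$, where each $\psi$ is as in Theorem 2.4(ii).

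For such a term, let $\alpha$ be given by that theorem, with $\nu=(j,k)$ if $k>0$ and $\nu=0$ if $k=0$. Extend $\alpha$ by zero on $V_{a+1}$. Then $\Phi\alpha=w_j^k\psi$, and so
$$w_j^kz_j\sigma_{a,\pm}\psi=\Phi\circ(z_j\sigma_{a,\pm}\,\alpha).$$
By Lemma 3.2, $z_j\sigma_{a,\pm}\alpha$ is a holomorphic $1$-form with values in $\mathcal End\,V$. ∎

**Proposition 4.2.** *There is an invariant $A\in H^0(\tilde Y;\Omega^1_{\tilde Y}\otimes\mathcal End\,V)$ such that $\nabla\Phi=\Phi\circ A$.*

*Proof.* Since $\Phi$ and $\nabla$ are invariant, the average of a solution is again a solution. So it suffices to show that the derivative of each term of $\Phi$ is divisible.

Let $0\le k\le N-2$ and $\delta=\delta_{(j,k+1)}$. Then $\nabla(w_j^{k+1}\delta)=w_j^kz_j\Gamma_j\,\xi'$, where, in a local trivialization of $\mathcal O(1)$ over $Y$,
$$\xi'=\Gamma_j\nabla\delta+(k+1)\Big(\frac{\Gamma_j}{Nf_j}\,df_j+2\,d\Gamma_j\Big)\delta .$$
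Since $f_j$ divides $\Gamma_j$, this formula shows that $\xi'$ is defined and holomorphic over $Y$. Since $\delta$ lies in $\mathcal I^{2k+2}F^0$, the form $\xi'$ lies in $\mathcal I^{2k+1}F^{-1}$. Finally $J_j$ divides $\Gamma_j$, so Lemma 4.1 applies with $\xi=(\Gamma_j/J_j)\xi'$.

It remains to treat $\nabla\delta_0$. By Theorem 2.4(i), it is a section of
$$\mathcal G=\mathcal I^{2N-1}F^{-1}\mathcal H_0\otimes\Omega^1_Y.$$
The three sections $w_j^N$ of $\mathcal O(Nr)$ have no common zero on $Y$. Their Koszul complex is therefore locally split exact, and it gives an exact sequence
$$0\to\mathcal G(-3Nr)\to\mathcal G(-2Nr)^{\oplus3}\to\mathcal G(-Nr)^{\oplus3}\to\mathcal G\to0.$$
Since $3Nr\le2s-12$, Lemma 1.5 shows that none of these sheaves has higher cohomology. Hence there are $\xi_j\in H^0(\mathcal G(-Nr))$ such that
$$\nabla\delta_0=\sum_jw_j^N\xi_j=\sum_jw_j^{N-1}z_j\Gamma_j^2\,\xi_j.$$
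As $N$ is even, $\mathcal H_0=\mathcal H_N$. So Lemma 4.1 applies to each term, with $k=N-1$ and $\xi=(\Gamma_j^2/J_j)\xi_j$. ∎

### *4.2. Descent to the simply connected surface.*

**Theorem 4.3.** *The simply connected projective surface $X$ carries a vector bundle $E$ which has a holomorphic connection and is unstable for every polarization. In particular $E$ is nontrivial, and has no flat holomorphic connection.*

*Proof.* By Proposition 4.2, $\nabla\circ\Phi=\Phi\circ(\nabla+A)$. Thus $\Phi$ commutes with parallel transport for the connections $\nabla+A$ on $V$ and $\nabla$ on $W$, and so it has constant rank. At a fixed point of $\iota$ all the $\delta_{(j,k)}$ vanish, so that $\Phi=\delta_0$ there. By Theorem 2.4(i), $\Phi$ is surjective. Its kernel $\tilde E$ is an equivariant bundle over $\tilde Y$, with the invariant holomorphic connection $\nabla+A$. Again by Theorem 2.4(i), $\iota$ acts trivially on the fibers of $\tilde E$ at the fixed points.

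Near each fixed point, averaging a local frame of $\tilde E$ gives an invariant frame. Hence $\tilde E$ descends to a vector bundle over $\tilde Y/\iota$. Let $E$ be its pullback to $X$. The connection descends away from the exceptional curves of $X\to\tilde Y/\iota$, and we must check that it extends over them.

Choose coordinates in which $\iota(x,y)=(-x,-y)$. In an invariant frame, the entries of the connection matrix are invariant $1$-forms. They are combinations of $x\,dx$, $y\,dx$, $x\,dy$, $y\,dy$ with invariant holomorphic coefficients. In the chart $t_1=x^2$, $t_2=y/x$ of $X$, these four forms are
$$\tfrac12dt_1,\qquad\tfrac12t_2\,dt_1,\qquad\tfrac12t_2\,dt_1+t_1\,dt_2,\qquad\tfrac12t_2^2\,dt_1+t_1t_2\,dt_2 .$$
The other chart is similar. Thus $E$ has a holomorphic connection. In particular it has degree zero for every polarization.

To prove instability, let $\bar U_a=U_a/F^{-\ell+1}U_a$ be the quotient of lowest level, and consider the quotient $\bar V=(\bar U_1\boxtimes\bar U_2)^{\oplus p}$ of $V$. Its constituents are inverses of ample line bundles on $Y$. By (1.1),
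$$\operatorname{rank}\bar V\ge\frac{p(M\rho)^2}{16\ell^2}>2q(M\rho)^2=\operatorname{rank}W.$$
Hence $V\to\bar V$ does not factor through $\Phi$, and the map $\tilde E\to\bar V$ is nonzero.

Let $\hat Y$ be the blowup of $\tilde Y$ at the fixed points. It is a finite double cover of $X$, and $E$ and $\tilde E$ have the same pullback to it. A polarization of $X$ pulls back to a polarization of $\hat Y$, for which all constituents of $\bar V$ have negative degree. If $E$ were semistable, its pullback would be semistable of degree zero and would have no nonzero map to $\bar V$. So $E$ is unstable, and in particular nontrivial. Since $X$ is simply connected by Proposition 3.3, $E$ has no flat holomorphic connection. ∎

**Corollary 4.4.** *For every smooth projective variety $X'$, there is a vector bundle over $X\times X'$ which has a holomorphic connection, but whose pullback to the universal cover has no flat holomorphic connection. In particular, in every dimension at least two there is a simply connected projective manifold carrying a nontrivial vector bundle with a holomorphic connection.*

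*Proof.* Pull $E$ back to $X\times X'$. The universal cover contains copies of $X$ on which the bundle restricts to $E$. For the last statement, take $X'$ to be a projective space. ∎

## References

1. M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. **64** (1968), 299–301.
2. M. F. Atiyah, *Complex analytic connections in fibre bundles*, Trans. Amer. Math. Soc. **85** (1957), 181–207.
3. I. Biswas, *Vector bundles with holomorphic connection over a projective manifold with tangent bundle of nonnegative degree*, Proc. Amer. Math. Soc. **126** (1998), 2827–2834.
4. I. Biswas and S. Dumitrescu, *Branched holomorphic Cartan geometries and Calabi–Yau manifolds*, arXiv:1706.04407.
5. ———, *Principal bundles with holomorphic connections over a Kähler Calabi–Yau manifold*, arXiv:2312.01399.
6. F. Campana, *Fibres multiples sur les surfaces: aspects géométriques, hyperboliques et arithmétiques*, Manuscripta Math. **117** (2005), 429–461.
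7. H. Esnault and E. Viehweg, *Lectures on Vanishing Theorems*, DMV Seminar 20, Birkhäuser, Basel, 1992.
8. M. Goresky and R. MacPherson, *Stratified Morse Theory*, Springer-Verlag, Berlin, 1988.
9. H. A. Hamm and Lê Dũng Tráng, *Lefschetz theorems on quasi-projective varieties*, Bull. Soc. Math. France **113** (1985), 123–142.
10. L. Lempert and E. Szabó, *Rationally connected varieties and loop spaces*, arXiv:math/0507449.
11. M. V. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. (4) **16** (1983), 305–344.
12. A. Paul, *Adapted connections on equivariant bundles and descent to GIT quotients*, arXiv:2612.51068.
13. A. Weil, *Généralisation des fonctions abéliennes*, J. Math. Pures Appl. **17** (1938), 47–87.
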